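\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{Khovanov homology at a fifth root of unity\\ for links in closed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\A{\mathbb A}
\def\Gm{\mathbb G_m}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\bJ{\mathbf J}
\def\Gr{\mathrm{Gr}}
\def\lra{\longrightarrow}
\def\wt{\widetilde}
\def\Zl{Z_{\mathrm{loc}}}

\begin{document}
\maketitle

\begin{abstract}
We assign a finite-dimensional graded vector space to a framed link in any
closed oriented 3-manifold. Its graded Euler characteristic is the $SO(3)$
Witten--Reshetikhin--Turaev invariant at a fifth root of unity. For links in
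the 3-sphere this space is the limit of a spectral sequence that starts at
Khovanov homology. The theory has a surgery exact triangle and is stronger than
its Euler characteristic. It is obtained by deforming Khovanov homology along
the cuspidal cubic curve.
\end{abstract}

\tableofcontents

\section{The Witten--Reshetikhin--Turaev invariant}

{\bf The Kauffman bracket.}
Fix a primitive tenth root of unity $\xi$, so that $\xi^5=-1$, and put
$\delta=-\xi^2-\xi^{-2}$. The Kauffman bracket $\langle K\rangle$ of a framed
link in $S^3$, evaluated at $\xi$, is $1$ on the empty link and $\delta$ on the
$0$-framed unknot. Raising a framing by one multiplies it by $-\xi^3$, and
\begin{equation}\label{skein}
 \xi\langle D_+\rangle-\xi^{-1}\langle D_-\rangle=(\xi^2-\xi^{-2})\langle D_0\rangle
\end{equation}
for oriented, blackboard framed diagrams that differ in one place by a positive
crossing, a negative crossing and the oriented smoothing. These properties
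determine the bracket.

\vspace{0.1in}

{\bf Links in 3-manifolds.}
Let $Y$ be a closed connected oriented 3-manifold and $K\subset Y$ a framed
oriented link, possibly empty. Present $Y$ as surgery on a framed link
$L=\bigcup_{i\in I}L_i$ in $S^3\setminus K$. Let $b_+$ and $b_-$ count the
positive and negative eigenvalues of the linking matrix of $L$, and write $L_J$
for the sublink indexed by $J\subset I$. The $SO(3)$
Witten--Reshetikhin--Turaev invariant at a fifth root of unity, also called the
Fibonacci invariant, is a combination of colored Jones polynomials
\cite{RT,BHMV}:
\begin{equation}\label{theta}
 \theta(Y,K)=c_+^{-b_+}c_-^{-b_-}\sum_{J\subset I}\delta^{|J|}\langle L_J\cup K\rangle,
 \qquad c_\pm=1+\delta^2(-\xi^3)^{\pm1}.
\end{equation}

To \emph{blow down} an unknotted component of $L$ of framing
$\varepsilon=\pm1$ is to delete it and give $-\varepsilon$ right-handed full
twists to the framed strands of $L\cup K$ that cross its spanning disc. Two
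presentations describe the same pair $(Y,K)$ exactly when they are related by
isotopies, blow-downs and their inverses \cite{FR,RT}.

\vspace{0.1in}

{\bf Categorification.}
For a finite-dimensional $\Z$-graded vector space $V$ put
$\chi(V)=\sum_j\xi^j\dim V^j$. Let $\beta=\xi^2/(\xi^2-1)$.

\begin{theorem}\label{main}
To each pair $(Y,K)$ one can assign a finite-dimensional $\Z$-graded complex
vector space $H(Y,K)$, whose isomorphism class is an invariant of the pair,
with the following properties.
\begin{enumerate}
\item[(a)] $\chi(H(Y,K))=\beta^{\,b_1(Y)}\,\theta(Y,K)$ for each choice of $\xi$.
\item[(b)] For $K\subset S^3$ there is a spectral sequence that converges to
$H(S^3,K)$ and starts, up to regrading and mirror image, at the Khovanov
homology of $K$ over $\C$.
\item[(c)] If $Y_n$ is the result of $n$-surgery on a framed knot in
$Y\setminus K$, there is an exact triangle of homogeneous maps
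$$\lra H(Y_n,K)\lra H(Y_{n+1},K)\lra H(Y,K)\lra H(Y_n,K)\lra$$
\item[(d)] $H(L(n,1),\emptyset)$ has dimension $n$ for $n\ge1$. In particular,
$H$ is not determined by $\theta$.
\end{enumerate}
\end{theorem}

We treat only this root of unity, the first at which the $SO(3)$ invariant is
non-trivial. We do not construct maps for cobordisms.

\vspace{0.1in}

{\bf Earlier work.}
The problem of categorifying quantum invariants of 3-manifolds goes back to
Crane and Frenkel \cite{CF}. Khovanov categorified the Jones polynomial
\cite{Kh1} and the colored Jones polynomial \cite{Kh2}, and proposed to reach
roots of unity through $p$-differentials \cite{Kh3}. That approach has produced
theories for links in $S^3$, most recently a version of the colored homology of
\cite{Kh2} at prime roots of unity \cite{QRSW}. Khovanov homology has been
extended to some special manifolds, such as connected sums of $S^1\times S^2$
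\cite{Ro,Wi}. Skein lasagna modules \cite{MWW} are defined for links in any
3-manifold, but depend on a 4-manifold that it bounds.

Our construction borrows several ideas. The varieties of lattices and the
kernels of crossings are those of Cautis and Kamnitzer \cite{CK1}, and the
deformation with one parameter for each component comes from \cite{BS,CK4}. The
third Reidemeister move is a form of the braid relation in \cite{BR}. That a
plane curve should give a differential on link homology is suggested by
\cite{Ba,OR}. The cusp was related to the Fibonacci theory, on physical grounds,
in \cite{DGNPY}. The way sublinks enter our definition recalls the link surgery
formula of \cite{MO}.

\section{First examples}\label{ex}

{\bf Complexes.}
We work over $\C$. A \emph{complex} will be $\Z$-graded with a differential of
degree $5$, and signs follow the parity of the degree. The shift $\{n\}$ raises
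degrees by $n$. Since $\xi^5=-1$, the number $\chi$ of the cohomology is
additive in exact triangles.

Our schemes carry an action of $\Gm$. An ordinary equivariant complex of sheaves
is regraded so that weight $a$ and cohomological degree $i$ become degree
$2a+5i$. Thus $[-1]=\{5\}$. We write $\cD(X)$ for the derived category of
complexes of quasi-coherent sheaves in the new sense. Formally, it consists of
$\C[u^{\pm1}]$-modules in the equivariant derived category, where $u$ has weight
$-5$ and cohomological degree $2$. An object is \emph{coherent} if its
cohomology sheaves are.

All functors are derived and all categories are stable $\infty$-categories. We
use base change, the projection formula and Zariski descent for quasi-coherent
sheaves on derived schemes \cite{GR}.

\vspace{0.1in}

{\bf The cuspidal cubic.}
Let $\Lambda=\C[t^2,t^3]$, with $\deg t=2$, and put $z=t^2$, $x=t^3$. We regard
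$\Lambda$ as a free $\C[z]$-module with basis $1,x$, and denote by $\gamma$ the
operator of multiplication by $x$. Adding one smooth point $\infty$ to
$\mathrm{Spec}\,\Lambda$ gives a projective curve $C$ of arithmetic genus one.

Let $\Sigma=\{0,2,3,\dots\}$. The monomials $t^n$ with $n\in\Sigma$, $n\le N$
form a basis of $H^0(C,\cO(N\infty))$. Those with $n\notin\Sigma$, $n>N$ form a
basis of $H^1(C,\cO(N\infty))$.

We will use the following consequence of the genus being one. A torsion-free
rank one sheaf on $C$ with $h^0-h^1=1$ has no non-zero map to $\cO=\omega_C$, so
it has $h^1=0$. One with $h^0-h^1=-1$ has no non-zero map from $\cO$, so it has
$h^0=0$.

\vspace{0.1in}

{\bf Surgeries on the unknot.}
For $N$-surgery on the unknot our definition will give $H^*(C,\cO(N\infty))$, up
to a shift. If $N>0$ the shift is $\{2-2N\}$, and
$$\chi=\xi^{2-2N}\,(1+\xi^4+\xi^6+\dots+\xi^{2N})
 =\frac{1+\delta^2\xi^{-2N}}{1+\delta^2\xi^{-2}},$$
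in agreement with (\ref{theta}). This number has period $5$ in $N$, while the
dimension is $N$.

For a general surgery link we first construct a complex with one variable $y_i$
for each component. We then extend it to $y_i=\infty$ in a way prescribed by the
linking matrix, and take global sections.

\section{A complex for links}

{\bf Lattices.}
For a finite set $I$ let $B_I=\mathrm{Spec}\,\C[y_i:i\in I]$, with $\deg y_i=4$.
Over a derived $B_I$-scheme, a \emph{lattice} is a rank two vector bundle on the
$z$-line, identified with $\Lambda$ away from the divisor
$\Xi=\{\prod_i(z-y_i)=0\}$. Lattices form the Beilinson--Drinfeld Grassmannian
$\Gr\to B_I$.

A loop in $\Gr$ based at $\Lambda$ is an automorphism $g$ of $\Lambda$ with an
identification $g\simeq1$ away from $\Xi$. Then $g-1$ is a section of
$R\Gamma_\Xi(\mathrm{End}\,\Lambda)$, the space of polar parts placed in
cohomological degree one. Summing residues over $\Xi$, we obtain a function
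\begin{equation}\label{w}
 w=\mathrm{Res}\ \mathrm{tr}\bigl(\gamma\,(g-1)\bigr)\,dz
\end{equation}
on the derived loop space $\Omega=B_I\times_{\Gr}B_I$. It has weight $5$ and
cohomological degree $-1$, hence degree $5$.

\vspace{0.1in}

{\bf Edges and crossings.}
An \emph{edge} at $y$ is a pair of lattices $V\supset V'$ whose quotient $Q$ is
a line bundle on $\{z=y\}$. It carries two more line bundles,
$$S=V'/(z-y)V,\qquad T=Q\otimes S^{-1}\{2\}.$$
If $V'$ is fixed, $V$ ranges over a projective line with canonical bundle
$T\{2\}$, on which $S$ is the quotient $\cO(1)$ of $V'|_y$. If $V$ is fixed,
$V'$ ranges over a projective line with canonical bundle $T^{-1}\{2\}$.

A \emph{crossing} is a square of lattices $W\supset A\supset F$,
$W\supset A'\supset F$, where $W\supset A$ and $A'\supset F$ are edges at $y$
and the other two inclusions are edges at $y'$. The spaces of edges and of
crossings are flat over each of their lattices, and depend only on its
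restriction to a finite thickening of the points. They are defined over derived
bases by base change.

Fix one lattice and let $y,y'$ be independent coordinates. The space $X$ of
crossings contains the loci
$$E=\{y=y',\ F=(z-y)W\},\qquad E'=\{y=y',\ A=A'\}.$$
\begin{enumerate}
\item[(X1)] $X$ is smooth, and forgetting one lattice is the blow-up of a smooth
subvariety of codimension two. The exceptional divisor is $E$ if we forget $A$
or $A'$, and $E'$ if we forget $W$ or $F$.
\item[(X2)] $E+E'$ is the divisor of $y-y'$. Each of $E,E'$ is a
$\P^1\times\P^1$-bundle over the $y$-line, and they meet transversally along a
curve of bidegree $(1,1)$ in each fiber.
\item[(X3)] Let $e,e'$ be the two edges at $y$, or the two edges at $y'$, with
$e$ containing $W$. Then $Q_e=Q_{e'}(E')$ and $S_e=S_{e'}(E)$, so that
$T_e=T_{e'}(E'-E)$.
\end{enumerate}
Indeed, given $W,A,F$, the lattice $A'$ is a line in $W|_{y'}$ containing the
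image of the line bundle $F/(z-y')A$. The zero scheme of this map of bundles is
the smooth locus $\{y=y',\,F=(z-y)W\}$. This proves (X1) for $A'$, and the other
cases are the same or dual. The inclusions induce maps $Q_{e'}\to Q_e$ and
$S_{e'}\to S_e$. They vanish exactly on $E'$ and on $E$, and their product is
$y-y'$ up to a unit. This gives (X2) and (X3).

\vspace{0.1in}

{\bf Diagrams.}
Let $D$ be an oriented link diagram in a square, with components indexed by $I$.
A \emph{labelling} of $D$ assigns a locally constant lattice to each region, an
edge at $y_i$ to each edge of the $i$-th component, and a crossing to each
crossing. The larger lattice lies to the left of each strand, and the left side
of the square is labelled by $\Lambda$.

Let $Z(D)$ be the derived space of labellings, that is, the homotopy limit of
the spaces of lattices, edges and crossings over the exit paths of the
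stratified square. It depends only on the planar isotopy class of the
underlying curve, and cutting the square into pieces expresses it as a fiber
product.

A \emph{level} is a horizontal segment that starts on the left side and is
transverse to $D$. Its labellings are sequences $V_0=\Lambda,V_1,\dots,V_m$, and
they form a tower $\cY$ of $\P^1$-bundles over $B_I$. Cut the square into
horizontal slabs with one cup, cap or crossing in each. Then $Z(D)$ is an
iterated fiber product of local complete intersections over such towers, so it
is a quasi-smooth derived scheme, proper over $B_I$. The right side of the
square carries a loop based at $\Lambda$. This gives a map $Z(D)\to\Omega$, and
we pull back $w$.

Rotate each crossing so that both strands point up. Let $\cL(D)$ be the line
bundle on $Z(D)$ which is the tensor product of
\begin{itemize}
\item $\cO(E)$ for each positive crossing;
\item $T$, respectively $T^{-1}$, for each point where $D$ heads straight down
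while turning left, respectively right.
\end{itemize}
A full rotation of a crossing changes $\cL(D)$ by the ratio of the products of
the bundles $T$ on the outgoing and on the incoming edges. This ratio is trivial
by (X3). Hence $\cL(D)$ depends only on the planar isotopy class of $D$. Also by
(X3),
\begin{equation}\label{switch}
 \mbox{\emph{changing a strand from over to under multiplies $\cL(D)$ by
 $S_{\mathrm{out}}\otimes S_{\mathrm{in}}^{-1}$,}}
\end{equation}
where the two bundles sit on the edges of that strand after and before the
crossing.

\vspace{0.1in}

{\bf Deforming the differential.}
Let $\cA$ be a perfect complex on $Z(D)$ and $\cY$ the variety of a level. The
direct image of $\cA$ on $\cY$ is a bounded coherent complex with an action of
the exterior algebra $\C[w]$. Adding $w$ to its differential produces a coherent
object
$$\Phi_\cY(\cA)\in\cD(\cY).$$
In invariant terms, we apply $R\mathrm{Hom}_{\C[w]}(\C,-)$ and invert the
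generator $u$ of $\mathrm{Ext}_{\C[w]}(\C,\C)$. On bounded complexes this
operation is exact and commutes with direct images, with base change and with
tensoring by perfect complexes. It commutes with external products if the
functions $w$ are added. It kills complexes of finite Tor-dimension over
$\C[w]$, because $u$ is nilpotent on them. We write $\Phi$ when $\cY=B_I$.

Call a point of $\cY$ \emph{stable} if $\gamma$ preserves all its lattices.

\begin{lemma}\label{support}
$\Phi_\cY(\cA)$ is supported on the stable points. Over the locus where all
$y_i\ne0$, this support is finite over $B_I$.
\end{lemma}

\emph{Proof:} Extend the level across the square, with lattices $V_0,\dots,V_n$
and variety $\cY'$. Take a point of $Z(D)$ at which $\gamma$ does not preserve
$V_a$. The algebra $\mathrm{End}\,V_a$ is its own annihilator for the residue
pairing, so some $\nu\in\mathrm{End}\,V_a$ has
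$\mathrm{Res}\ \mathrm{tr}(\gamma\nu)\,dz\ne0$. Moving $V_{a+1},\dots,V_n$
infinitesimally by $\nu$ gives a tangent vector $v$ to $\cY'$. Its image under
the map $V_n:\cY'\to\Gr$ is the polar part of $\nu$, a tangent vector to $\Gr$
at $V_n=\Lambda$.

The scheme $Z(D)$ is a fiber product over $\cY'$, and $Z(D)\to\Omega$ is a map
of fiber products lying over $\cY'\to\Gr$. Therefore $v$ defines a class in
$H^1$ of the tangent complex of $Z(D)$, on which $dw$ takes the value
$\pm\mathrm{Res}\ \mathrm{tr}(\gamma\nu)\,dz\neq0$. It follows that
$Z(D)\to\mathrm{Spec}\,\C[w]$ is quasi-smooth near this point, and so has finite
Tor-dimension. By properness, the direct image of $\cA$ has finite Tor-dimension
over $\C[w]$ near every unstable point of $\cY$. This proves the first claim.

If $y\ne0$, then $\gamma$ has distinct eigenvalues $\pm y^{3/2}$ on the fiber at
$y$ of any lattice it preserves. So there are only two choices at each step of
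the tower. $\square$

\begin{lemma}\label{left}
Let $e$ be the first edge met by a level. If $e$ points up, taking the
coefficient of $x$ defines a map $S_e\to\cO\{6\}$. If $e$ points down, the
vector $1\in\Lambda$ defines a map $\cO\to S_e$. After tensoring with a perfect
complex and applying $\Phi$, these maps become isomorphisms.
\end{lemma}

\emph{Proof:} A line in $\Lambda|_y$ preserved by $\gamma$ does not contain $1$.
So both maps are invertible at stable points, and Lemma~\ref{support} applies.
$\square$

\vspace{0.1in}

{\bf Factorization.}
A \emph{factorizable complex} is a collection $M_J\in\cD(B_J)$, $J\subset I$,
with $M_\emptyset=\C$ and with an isomorphism $M_J\cong\boxtimes_kM_{J_k}$ for
each partition $J=\bigsqcup_kJ_k$. This isomorphism is defined over the open set
where points from different parts are distinct. The isomorphisms must be
transitive under refinement, with all higher homotopies; compare \cite{BD}.
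Factorizable schemes, and factorizable sheaves on them, are defined in the same
way.

Over such an open set, Zariski gluing on the $z$-line identifies a lattice with
a collection of lattices, one for each part. The function (\ref{w}) becomes the
sum of the corresponding functions, since it is linear in $g-1$. A crossing of
strands from different parts becomes a pair of independent edges, and $E$ is
empty. Thus the schemes $Z(D_J)$ of the subdiagrams, their line bundles and the
varieties of levels are factorizable. These identifications are isomorphisms of
moduli problems and of line bundles on classical schemes, so they come with all
the required homotopies. Applying $\Phi$ we get a factorizable complex
\begin{equation}\label{M}
 M_J=\Phi(\cL(D_J))\Bigl\{\sum_{i\in J}(3+3r_i)\Bigr\},
\end{equation}
where $r_i$ is the writhe of the $i$-th component of $D$ taken alone.

\vspace{0.1in}

{\bf Reidemeister moves.}

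\begin{prop}\label{reid}
Up to isomorphism, the factorizable complex $M$ depends only on the oriented
link.
\end{prop}

\emph{Proof:} Let $\Zl$ and $\Zl'$ be the spaces of labellings of a disc before
and after a move, and $Z_\partial$ that of its boundary circle. The function $w$
is pulled back from the complement of the disc. By base change it suffices to
identify the direct images of the two line bundles on $Z_\partial$. We may work
over the variety of a level that ends in the disc, and give each strand of the
disc its own variable; the general case follows by base change.

Each identification below is composed of restriction, adjunction and truncation
maps, and of isomorphisms of line bundles on classical schemes. All of them are
formed from factorizable data, and are therefore factorizable.

\emph{First move.} Here $\Zl$ is the derived zero locus, in the fiber $E\cup E'$
of $X$, of the section expressing that $A=A'$. This section generates the ideal
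of $E'$. The divisor $E'$ is a $\P^1$-bundle over $\Zl'$, whose fiber
parametrizes the lattice inside the curl. This fiber has canonical bundle
$T^{\pm1}\{2\}$, where the sign is that of the turning of the curl. The section
lies in the tangent bundle of the opposite projective line, in which $A$ and
$A'$ vary. Hence the structure sheaf of $\Zl$ has two cohomology sheaves,
$$\cO_{E'}\ \mbox{ in degree }0,\qquad
 \cO_{E'}(-E)\otimes T^{\mp1}\{2\}\ \mbox{ in degree }-1.$$
The bundle $\cO(E)$ has degree $1$ on the fibers.

For a negative curl $\cL=T^{\pm1}$. The second sheaf becomes $\cO(-1)$ on the
fibers and contributes nothing, while the first has direct image $\cO\{3\}$. For
a positive curl $\cL=T^{\pm1}(E)$. Now the first sheaf contributes nothing, and
the second gives $\cO\{2\}[1]=\cO\{-3\}$. These shifts are cancelled by the term
$3r_i$ in (\ref{M}).

\emph{Second move.} The two crossings share the lattice $V$ of the bigon and its
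two neighbours. So $\Zl$ is the fiber square of one of the blow-ups (X1), given
in local coordinates by an equation $b(\mu-\mu')=0$. It is a classical scheme,
the union of the diagonal copy of $X$ and of a second component, on which $V$
moves freely in a projective line. The ideal of the diagonal is a line bundle on
the second component, trivial on these lines.

If the strands are parallel, $\cL=\cO(E)$ has degree $-1$ on the lines. If they
are antiparallel, $\cL=\cO(E)\otimes T^{\pm1}$, with $T^{\pm1}$ on a side of the
bigon, and the degree is $1-2=-1$. In either case the direct image of $\cL$
equals that of its restriction to the diagonal.

In the parallel case this restriction is $\cO(E)$. In the antiparallel case (X3)
identifies it with $\cO(E')$ times the line bundle of the straightened strands.
The map from the diagonal to $\Zl'$ is a blow-up with exceptional divisor $E$ in
the first case and $E'$ in the second. For a blow-up of a smooth center of
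codimension two, the line bundle of the exceptional divisor has direct image
$\cO$. This proves invariance.

\emph{Third move.} Given the other moves, it is enough to treat the braid
relation with three negative crossings \cite{Po}. Then $\cL=\cO$. With the
leftmost lattice fixed, $\Zl$ is quasi-smooth of virtual dimension $6$ and maps
to $\A^3$. It is smooth and irreducible over the locus of distinct points. Where
exactly two points coincide, its fiber is $(E\cup E')\times\P^1$, of dimension
$3$.

Over the small diagonal the fiber has dimension at most $4$. Indeed, the
labellings up to the first crossing form a space of dimension $3$. The second
crossing adds a line only over a divisor, since the rightmost lattice moves
freely, and the third adds at most a line. So the locus where some points
coincide has dimension at most $5$. Consequently $\Zl$ is a classical, reduced
and irreducible local complete intersection.

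Let $Z_0$ be the classical scheme underlying $Z_\partial$. The one interior
lattice ranges over a $\P^1$-bundle on $Z_0$, in which $\Zl$ is cut out by
equations linear along the fibers. The ideal of $\Zl$ is thus locally a quotient
of a sum of copies of $\cO(-1)$, and has no higher direct image. Hence the
direct image of $\cO_{\Zl}$ is the structure sheaf of the scheme-theoretic image
of $\Zl$. That image is the reduced closure of the part of $Z_0$ over distinct
points, and it is the same for $\Zl'$. $\square$

\vspace{0.1in}

The proof allows extra vector bundles pulled back from outside the disc. We need
one more local computation.

\begin{lemma}\label{circle}
A small counterclockwise circle with variable $y$, in a region with lattice $V$,
can be erased at the cost of tensoring with $\cO\{3\}\oplus\cO\{-3\}$, up to
extension. If the circle carries an extra factor $S$, erasing it amounts to
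tensoring with $V|_y\{-3\}$.
\end{lemma}

\emph{Proof:} A labelling consists of the inner lattice $W\supset V$ and a loop
in the projective line of its sublattices. So $\cL=T$ has two cohomology sheaves
on the line of lattices $W$: the bundle $T$ in degree $0$ and $\cO\{2\}$ in
degree $-1$. Their direct images give the first claim. After tensoring with $S$
the first sheaf becomes $\cO(-1)$, and the second has direct image
$V|_y\{2\}[1]$. $\square$

\section{Extension to infinity}

{\bf Truncation by degree.}
For a complex $M$ let $\tau_nM$ be the subcomplex spanned by all elements of
degree at most $n-5$ and the cycles of degree at most $n$. Its cohomology is the
part of $H(M)$ in degrees at most $n$.

If $M$ is a module over an evenly graded ring $A$, then $\bigoplus_n\tau_nM$ is
a module over $\bigoplus_nA_{\le n}=A[\sigma]$, where $\sigma$ acts by the
inclusions $\tau_n\subset\tau_{n+1}$. Use the index $n$ as the weight of a
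second copy of $\Gm$. For $X=\mathrm{Spec}\,A$ we obtain an object $\widehat M$
on the stack $[(X\times\A^1)/\Gm]$, equal to $M$ on the open part
$X=\{\sigma\ne0\}$. It keeps the original grading, with $\deg\sigma=0$.

The cohomology of $\widehat M$ is $H(M)[\sigma]$. Comparing cohomology, we see
that the functor $M\mapsto\widehat M$
\begin{itemize}
\item preserves coherence and commutes with restriction to invariant affine open
sets, so that it is defined on any smooth $\Gm$-variety;
\item is symmetric monoidal for external products, once the variables $\sigma$
are identified;
\item commutes with tensoring by graded vector bundles;
\item commutes with direct images of coherent objects whose support is finite
over the target.
\end{itemize}
This functor is not exact. We will apply it only to isomorphisms and to short
exact sequences of sheaves with zero differential.

\vspace{0.1in}

{\bf The compactification.}
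Let $\cX_I$ be the toric Deligne--Mumford stack whose rays in $\Z^I$ are
generated by the vectors $e_i$ and $-4\sum_{i\in J}e_i$, for non-empty
$J\subset I$. Denote the corresponding divisors by $\Delta_i^0$ and $\Delta_J$.
A cone is spanned by the rays of a flag of non-empty sets
$\bJ=(J_1\subsetneq\dots\subsetneq J_r)$ and by some $e_i$ with $i\notin J_r$.
The stack $\cX_I$ is smooth and proper, and $B_I$ is the complement of the
divisors $\Delta_J$. Along $\Delta_J$ the points $y_i$, $i\in J$, go to infinity
together.

A flag has blocks $I_k=J_k\setminus J_{k-1}$, where $J_0=\emptyset$, and a last
block $I_{r+1}=I\setminus J_r$. Write $B_J^\circ\subset B_J$ for the set where
no coordinate vanishes. The toric chart of $\bJ$ is
$$\bigl[\,(B^\circ_{I_1}\times\dots\times B^\circ_{I_r}\times B_{I_{r+1}}\times\A^r)\,/\,\Gm^r\,\bigr].$$
The $k$-th factor $\Gm$ acts on the first $k$ blocks through the degree, and on
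the coordinate $\sigma_k$ of $\A^r$ with weight one. For $i\in I_k$ the function
$y_i$ is the $i$-th coordinate divided by $(\sigma_k\cdots\sigma_r)^4$, and
$\Delta_{J_k}=\{\sigma_k=0\}$.

Remove from this chart the closures of the diagonals $y_i=y_j$ with $i,j$ in
different blocks, and call the result $\mathcal U_\bJ$. It contains the locus
$\sigma_1=\dots=\sigma_r=0$. Hence these open sets cover $\cX_I$, and
$\mathcal U_\bJ\cap\mathcal U_{\bJ'}\subset\mathcal U_{\bJ\cap\bJ'}$.

Let $M$ be a coherent factorizable complex. On $\mathcal U_\bJ$ take the object
$$\widehat M_{I_1}\boxtimes\dots\boxtimes\widehat M_{I_r}\boxtimes M_{I_{r+1}},$$
where the $k$-th factor is formed on $B^\circ_{I_k}$ and its variable $\sigma$
is replaced by $\sigma_k\cdots\sigma_r$. Where $\sigma_k\ne0$, factorization and
the monoidal property identify this object with the one for the flag with $J_k$
omitted. These identifications are transitive, with higher homotopies, because
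those of $M$ are. So on an intersection of several charts we may use the object
of the common subflag. By Zariski descent the objects glue to a coherent
extension
$$\wt M\in\cD(\cX_I)$$
of $M_I$, which is functorial in $M$.

The same gluing applies to the factorizable variety $\cY$ of a level. It yields
a smooth stack with a proper map $p:\wt\cY\to\cX_I$, and an extension $\wt\cK$
of any factorizable complex $\cK$ on $\cY$. Call a point of $\wt\cY$ stable if
it is stable in each block. If $\cK$ is coherent and supported on stable points,
and $\cA$ is a factorizable vector bundle, the properties listed above give
\begin{equation}\label{push}
 \bigl(p_*(\cK\otimes\cA)\bigr)^\sim\cong p_*(\wt\cK\otimes\wt\cA).
\end{equation}

For an integer function $d$ on subsets, with $d(\emptyset)=0$, we write
$\cA(d)=\cA\otimes\cO(\sum_Jd(J)\Delta_J)$. If $n$ is an additive function, then
\begin{equation}\label{shift}
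 \mbox{the extension of }(M_J\{n(J)\})_{J\subset I}\mbox{ is }\wt M(-n)\{n(I)\}.
\end{equation}

\vspace{0.1in}

{\bf The sheaf of a framed link.}
Let $L$ be an oriented link with framings $f_i$ and linking numbers $lk_{ij}$.
Put
$$d_L(J)=2\sum_{i\in J}f_i-2\sum_{\{i,j\}\cap J\ne\emptyset}lk_{ij},$$
the second sum being over unordered pairs of distinct components. With $M$ as in
(\ref{M}), define
$$\cH(L)=\wt M(d_L)\{-d_L(I)\}\in\cD(\cX_I).$$
By Proposition~\ref{reid}, this coherent object is an invariant of the framed
oriented link.

\section{Blowing down}

Let $U_\varepsilon$ be an oriented unknot of framing $\varepsilon$ in the
complement of $L$. Forgetting its variable gives a flat proper map
$\pi:\cX_{I\cup U}\to\cX_I$. The fibers of $\pi$ are chains of rational orbifold
curves, and $\pi^*\Delta_J=\Delta_J+\Delta_{J\cup U}$.

\begin{prop}\label{kirby}
(a) Let $\varepsilon=\pm1$, and let $L'$ be obtained by blowing down
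$U_\varepsilon$. Then $\pi_*\cH(L\cup U_\varepsilon)$ is isomorphic to
$\cH(L')\{-2\}$ if $\varepsilon=1$, and to $\cH(L')\{9\}$ if $\varepsilon=-1$.

(b) For every integer $\varepsilon$ there is an exact triangle
$$\pi_*\cH(L\cup U_\varepsilon)\{-2\}\lra\pi_*\cH(L\cup U_{\varepsilon+1})\lra\cH(L).$$
\end{prop}

The proof occupies the rest of this section.

Draw the $m$ strands that cross the disc of $U$ vertically, at the far left of a
diagram $D$ of $L$. Choose which end is up so that $U$ is a counterclockwise
circle, with its lower arc under the strands and its upper arc over them. Put
$o_a=1$ if the $a$-th strand points up and $o_a=-1$ otherwise. We write $a\in J$
if its component lies in $J$, and $y_a$ for the variable of that component. Let
$$\ell_J=\sum_{a\in J}o_a,\qquad \ell=\ell_I,\qquad N=\varepsilon+\ell.$$
Then $lk(U,L_i)=-\ell_i$. The variable of $U$ will be called $z$.

Let $\cY$ be the variety of the level that crosses the $m$ strands, with
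lattices $V_0=\Lambda,\dots,V_m$ and line bundles $Q_a,S_a$. Let $\cK$ be the
factorizable complex $\Phi_\cY(\cL(D))$, shifted as in (\ref{M}). Thus
$M(L)=p_*\cK$.

\vspace{0.1in}

{\bf The belt.}
Compare $L\cup U$ with the diagram in which $U$ passes over all strands. The
factors (\ref{switch}) along the lower arc telescope to
$S_{\mathrm{right}}\otimes S_{\mathrm{left}}^{-1}$, where these bundles sit on
the rightmost and leftmost edges of $U$. The leftmost edge points down, and
Lemma~\ref{left} removes $S_{\mathrm{left}}$. Now second Reidemeister moves
slide $U$ off to the right, into the region of $V_m$, where it is erased by
Lemma~\ref{circle}. The shift $\{-3\}$ cancels the one in (\ref{M}). We obtain
an isomorphism of factorizable complexes
\begin{equation}\label{belt}
 M(L\cup U)_{J\cup U}\cong p_*(\cK_J\otimes V_m|_z),\qquad
 M(L\cup U)_J\cong p_*\cK_J.
\end{equation}

\vspace{0.1in}

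{\bf The full twist.}
A right-handed full twist is the product of $m$ braids. In the $a$-th of them,
the $a$-th strand travels to the far left under its predecessors and returns
over them. By (\ref{switch}), the line bundle of this braid is that of a trivial
braid with the same shadow, multiplied by
$(S_{\mathrm{left}}\otimes S_a^{-1})^{o_a}$. For the inverse braid the factor is
inverted. Lemma~\ref{left} replaces $S_{\mathrm{left}}$ by $\cO\{6\}$ when
$o_a=1$ and by $\cO$ when $o_a=-1$. We then straighten the trivial braids.

The $-\varepsilon$ twists change $r_i$ by $-\varepsilon(\ell_i^2-m_i)$, where
$m_i$ is the number of strands that belong to $L_i$. Collecting the shifts and
putting $\mathbf S=\bigotimes_aS_a^{o_a}$, we get
\begin{equation}\label{twist}
 M(L')_J\cong p_*(\cK_J\otimes\mathbf S^\varepsilon)\{n(J)\},\qquad
 n(J)=-3\varepsilon\ell_J-3\varepsilon\sum_{i\in J}\ell_i^2 .
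\end{equation}
Blowing down subtracts $\varepsilon\ell_i\ell_j$ from each entry of the linking
matrix. It follows that $d_{L'}-n=d_L+\varepsilon h$, where
$$h(J)=3\ell_J-\ell_J^2+2\ell\,\ell_J .$$
By (\ref{push}) and (\ref{shift}),
\begin{equation}\label{Lprime}
 \cH(L')\cong p_*\bigl(\wt\cK\otimes\wt{\mathbf S}^{\,\varepsilon}(d_L+\varepsilon h)\bigr)
 \{-d_L(I)-\varepsilon h(I)\}.
\end{equation}

\vspace{0.1in}

{\bf Integration along the belt.}
The compactification of $\cY\times\A^1_z$ is
$\wt\cY\times_{\cX_I}\cX_{I\cup U}$. We again write $\pi$ for its projection to
$\wt\cY$. The bundles $V_a|_z$ extend to rank two bundles $\wt V_a$ on it, and
$\cK\boxtimes\cO$ extends to $\pi^*\wt\cK$. We have $d_{L\cup U}=\pi^*d_L+e$,
where
$$e(J)=2\ell_J,\qquad e(J\cup U)=2N\qquad(J\subset I).$$
Put $\cB=\wt V_m(e)$ and $R_\varepsilon=\pi_*\cB$, a perfect complex on
$\wt\cY$. By (\ref{belt}), (\ref{push}) and the projection formula,
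\begin{equation}\label{Lplus}
 \pi_*\cH(L\cup U_\varepsilon)\cong
 p_*\bigl(\wt\cK(d_L)\otimes R_\varepsilon\bigr)\{-d_L(I)-2N\}.
\end{equation}

\begin{lemma}\label{fiber}
At a stable point of $\wt\cY$, the fiber of $R_\varepsilon$ is
$R\Gamma(C,\mathcal F(\varepsilon\infty))$. Here $\mathcal F$ is a torsion-free
rank one sheaf with $h^0=h^1$, which does not depend on $\varepsilon$. The
natural map $R_\varepsilon\to R_{\varepsilon+1}$ is induced by the inclusion of
these sheaves.
\end{lemma}

\emph{Proof:} Suppose that the point lies on the divisors of the flag
$(J_1,\dots,J_r)$ and on no others. The fiber of $\pi$ has one component for
each block $I_k$. On the open part of that component, $\cB$ is the lattice $V_m$
of the block. Being preserved by $\gamma$, this lattice is a fractional ideal of
colength $\ell_{I_k}$, in $\C[t^{\pm1}]$ if $k\le r$ and in $\Lambda$ if
$k=r+1$.

Put $N_k=N-\ell_{J_k}$. Near the node between the components $k$ and $k+1$, the
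bundle $\cB$ is spanned by the monomials $t^n$. Let $\sigma'$ and $\sigma''$ be
the equations of $\Delta_{J_k}$ and $\Delta_{J_k\cup U}$, so that the fiber is
$\sigma'\sigma''=0$. The local sections there are spanned by the products
$t^n\sigma'^{\,a}\sigma''^{\,b}$ with $ab=0$ and $a-b=2(n-N_k)$. Thus the
monomials with $n>N_k$ live on the component $k$, those with $n<N_k$ live on the
component $k+1$, and $t^{N_k}$ is glued across the node. At the far end of the
first component the condition is $n\le N_0=N$.

Therefore $\cB$ has the same cohomology as a rank one sheaf on the curve $C$
with a chain of $r$ projective lines attached at $\infty$. On the $k$-th line
this sheaf is a line bundle of degree $N_{k-1}-N_k-\ell_{I_k}=0$. So restriction
to $C$ is an isomorphism on cohomology. On $C$ the sheaf is the fractional ideal
of the last block with a pole of order $N_r$ allowed at $\infty$, and
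$h^0-h^1=N_r-\ell_{I_{r+1}}=\varepsilon$. $\square$

\begin{lemma}\label{det}
For every $\varepsilon$,
$\ \det R_\varepsilon\cong\wt{\mathbf S}(h)\{N^2+N-2-4\ell-2\ell^2\}$.
\end{lemma}

\emph{Proof:} We use the determinant of cohomology \cite{KM}, and record orders
along a divisor $\Delta_J$. Write $\lambda=\ell_J$.

Consecutive bundles $\wt V_{a-1},\wt V_a$ differ by $\wt Q_a$, supported on the
section $z=y_a$ of $\pi$. Over the generic point of $\Delta_J$ this section
meets $\Delta_{J\cup U}$ if $a\in J$, and $\Delta_J$ otherwise. So the
restriction of $\cO(e)$ to it has order $2N$ or $2\lambda$, respectively. Hence
\begin{equation}\label{d1}
 \det R_\varepsilon\cong\det\pi_*\wt V_0(e)\otimes\bigotimes_a\wt Q_a^{-o_a}
 \otimes\cO\bigl(-2N\lambda-2\lambda(\ell-\lambda)\bigr).
\end{equation}

The complex $\pi_*\wt V_0(e)$ splits into summands indexed by the monomials
$t^n$. Over $B_I$ it is the constant complex $R\Gamma(C,\cO(N\infty))$, whose
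determinant has degree $N^2+N-2$ by Section~\ref{ex}. Near the generic point of
$\Delta_J$, cover the family of curves by three toric open sets, containing
respectively $z=0$, the node and $z=\infty$. Put $k=N-n$. On these sets the
coefficient of $t^n$ may have a pole of order $2\lambda$, $\min(2\lambda,2k)$
and $2k$. It must vanish on the first set if $n\notin\Sigma$, and on the third
if $k<0$. On the overlaps of consecutive sets the orders are $2\lambda$ and
$2k$, and the two remaining terms of the \v Cech complex cancel. So the order of
the determinant is
$$2\sum_{n\in\Z}\bigl(\lambda\,[n\in\Sigma]+k\,[k\ge0]-\max(\lambda,k)\bigr)
 =2\lambda(N-\lambda)+\lambda(\lambda-1),$$
where a bracket is $1$ if its condition holds and $0$ otherwise. To evaluate the
sum, write $\max(\lambda,k)=\lambda[k<\lambda]+k[k\ge\lambda]$ and use
Riemann--Roch for $\cO((N-\lambda)\infty)$. Thus
\begin{equation}\label{d2}
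 \det\pi_*\wt V_0(e)\cong\cO(2N\lambda-\lambda^2-\lambda)\{N^2+N-2\}.
\end{equation}

Finally, $Q_a\otimes S_a$ is the determinant of the larger of $V_{a-1},V_a$ at
$z=y_a$. It is generated by $(1\wedge x)\prod_b(z-y_b)^{o_b}$, where $b<a$, and
$b=a$ is included if $o_a=-1$. Along $\Delta_J$ this generator has a pole of
order
$$6\,[a\in J]+4\sum_bo_b\,[a\in J\mbox{ or }b\in J].$$
Multiply by $o_a$ and sum over $a$. If $m_+$ strands of $J$ point up and $m_-$
point down, the result is
$$g(J)=6\lambda+2(\lambda^2-m_+-m_-)+4\lambda(\ell-\lambda)+4m_-
 =4\lambda-2\lambda^2+4\lambda\ell.$$
The degree of the product of the generators is $g(I)=4\ell+2\ell^2$. Therefore
\begin{equation}\label{d3}
 \bigotimes_a\wt Q_a^{-o_a}\cong\wt{\mathbf S}(g)\{-4\ell-2\ell^2\}.
\end{equation}
The orders in (\ref{d1}), (\ref{d2}) and (\ref{d3}) add up to
$3\lambda-\lambda^2+2\lambda\ell=h(J)$. $\square$

\vspace{0.1in}

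\emph{Proof of Proposition~\ref{kirby}:} By Lemma~\ref{support}, the right side
of (\ref{Lplus}) depends only on the restriction of $R_\varepsilon$ to a
neighbourhood of the stable points.

(a) By Lemma~\ref{fiber} and Section~\ref{ex}, the fiber of $R_\varepsilon$ at a
stable point is one-dimensional. It lies in cohomological degree $0$ if
$\varepsilon=1$ and in degree $1$ if $\varepsilon=-1$. So near the stable points
$R_\varepsilon$ is a shifted line bundle, and
$$R_\varepsilon\cong(\det R_\varepsilon)^\varepsilon\,\{5(1-\varepsilon)/2\}.$$
Substitute this and Lemma~\ref{det} into (\ref{Lplus}). The result is
(\ref{Lprime}) shifted by
$$\varepsilon(N^2+N-2-4\ell-2\ell^2)+\tfrac52(1-\varepsilon)-2N+\varepsilon(3\ell+\ell^2)
 =1-3\varepsilon+\tfrac52(1-\varepsilon),$$
which is $-2$ for $\varepsilon=1$ and $9$ for $\varepsilon=-1$.

(b) By Lemma~\ref{fiber}, near the stable points the cone of
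$R_\varepsilon\to R_{\varepsilon+1}$ is a line bundle in cohomological degree
zero. By Lemma~\ref{det} this line bundle is $\cO\{2N+2\}$. The triangle now
follows from (\ref{Lplus}). $\square$

\section{Categorification of the Witten--Reshetikhin--Turaev invariant}

{\bf Definition.}
Let $(L,K)$ present the pair $(Y,K)$, and orient $L$ in any way. Index the
components of $L$ by $I$ and those of $K$ by $I'$. In $\cX_{I\cup I'}$ let
$\Delta_K^0=\bigcap_{j\in I'}\Delta_j^0$ be the locus where the variables of $K$
vanish. Put
$$G(L;K)=H^*\bigl(\Delta_K^0,\ \cH(L\cup K)|_{\Delta_K^0}\bigr)\{-3|I'|\},$$
$$H(Y,K)=G(L;K)\{2b_+-9b_-\}.$$
These spaces are finite-dimensional, being the cohomology of a coherent object
on a proper Deligne--Mumford stack.

\vspace{0.1in}

{\bf Invariance.}
We have $\pi^*\Delta_j^0=\Delta_j^0$, so Proposition~\ref{kirby} can be
restricted to $\Delta_K^0$. Blowing down a component of framing $\varepsilon$
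lowers $b_\varepsilon$ by one and preserves $b_{-\varepsilon}$. By
Proposition~\ref{kirby}(a), it does not change $H(Y,K)$.

It remains to reverse the orientation of a component $L_i$. Blowing up along
circles around one or two strands of $L_i$, we can change its framing and its
crossings. So we can make it an unknot of framing $1$. Blowing it down then
gives the same oriented link for both of its orientations. Hence the isomorphism
class of $H(Y,K)$ is an invariant of the pair.

\vspace{0.1in}

{\bf The surgery triangle.}
Let $L_i$ be any component, and write $L(f)$ for the link in which it has
framing $f$. Blow up so that $L_i$ becomes unknotted. This shifts the gradings
of the spaces $G$ for $L(f-1)$, $L(f)$ and $L\setminus L_i$ by the same amount.
Proposition~\ref{kirby}(b) therefore gives an exact triangle
\begin{equation}\label{tri}
 G(L(f-1);K)\{-2\}\lra G(L(f);K)\lra G(L\setminus L_i;K).
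\end{equation}
Any framed knot in $Y\setminus K$ can be added to a surgery presentation, so
this proves Theorem~\ref{main}(c).

For the $N$-framed unknot, formula (\ref{Lplus}) with $m=0$ gives
$G=H^*(C,\cO(N\infty))\{-2N\}$. This justifies the example in Section~\ref{ex}
and proves Theorem~\ref{main}(d).

\vspace{0.1in}

{\bf Links in the 3-sphere.}
Let $Z(D)_0$ be the derived fiber of $Z(D)$ over the origin of $B_I$. If $D$ is
a diagram of $K\subset S^3$, then $H(S^3,K)$ is a shift of the cohomology of
$R\Gamma(Z(D)_0,\cL(D))$ with $w$ added to the differential. Filtering by powers
of $u$ gives a spectral sequence that starts at $H^*(Z(D)_0,\cL(D))$.

Take for $D$ a closed braid. Pass to dual lattices and multiply them by powers
of $z$, so that all inclusions along a level increase. Then the levels and slabs
become the varieties and correspondences of \cite{CK1}. Up to shifts, the two
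crossing kernels of that paper are $\cO$ and $\cO(-E')\cong\cO(E)$ on
$E\cup E'$. Its cup and cap on a closing arc together contribute the canonical
bundle of the line of inner lattices, which is our factor $T^{\pm1}$. So
$H^*(Z(D)_0,\cL(D))$ is the link homology of \cite{CK1}, shown there to be
isomorphic to Khovanov homology after a change of bigrading. This proves
Theorem~\ref{main}(b).

\begin{lemma}\label{bracket}
For a framed link $L$ with $b$ components, the fiber of $\cH(L)$ at the origin
has $\chi=\xi^{3b}\langle L\rangle$.
\end{lemma}

\emph{Proof:} Put $\chi_D=\chi(H^*(Z(D)_0,\cL(D)))$. Adding $w$ to the
differential does not change this number. On the fiber $E\cup E'$ of a crossing
there are exact sequences
$$0\to\cO_E(-E')\to\cO\to\cO_{E'}\to0,\qquad
 0\to\cO_{E'}\to\cO(E)\to\cO_E(-E')\{-4\}\to0,$$
by (X2). The sheaf $\cO_{E'}$ corresponds to the oriented smoothing. Hence
$$\xi^4\chi_{D_+}-\chi_{D_-}=(\xi^4-1)\chi_{D_0}.$$
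So $\xi^{\mathrm{writhe}(D)}\chi_D$ satisfies (\ref{skein}). By the proof of
Proposition~\ref{reid} it is a regular isotopy invariant, and a positive curl
multiplies it by $\xi^{-2}=-\xi^3$. By Lemma~\ref{circle} it takes the value
$\xi^3+\xi^{-3}=\delta$ on a circle. It therefore equals $\langle D\rangle$.

For the blackboard framing, the shifts in (\ref{M}) and in the definition of
$\cH(L)$ add up to $3b+\mathrm{writhe}(D)$. $\square$

\vspace{0.1in}

{\bf The Euler characteristic.}
For any framed link $L$ put $\varphi(L)=\chi(G(L;\emptyset))$, and define $\psi$
by
\begin{equation}\label{psi}
 \varphi(L)=\sum_{J\subset I}\beta^{|I\setminus J|}\,\psi(L_J).
\end{equation}
Let $s_i$ be the operator that lowers the framing $f_i$ by one. The triangle
(\ref{tri}) gives
$$\varphi(L)=\xi^{-2}s_i\varphi(L)+\varphi(L\setminus L_i).$$
Since $\beta=\xi^{-2}\beta+1$, the difference
$\varphi(L)-\beta\varphi(L\setminus L_i)$ is an eigenvector of $s_i$ with
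eigenvalue $\xi^2$. Inverting (\ref{psi}), we conclude that
$s_i\psi(L)=\xi^2\psi(L)$ for every component.

The function $y_i$ has degree $4$ and divisor
$\Delta_i^0-4\sum_{J\ni i}\Delta_J$. So $\cH(L)(-\Delta_i^0)$ is the sheaf of
the link with $f_i$ lowered by two, and restriction to $\Delta_i^0$ acts on
Euler characteristics as $1-s_i^2$. This operator kills the terms of (\ref{psi})
with $i\notin J$, and multiplies the others by $1-\xi^4$. Restricting to all the
divisors $\Delta_i^0$ and using Lemma~\ref{bracket}, we find
$$\psi(L)=\Bigl(\frac{\xi^3}{1-\xi^4}\Bigr)^{|I|}\langle L\rangle
 =(\beta\delta)^{|I|}\langle L\rangle .$$
The last equality holds because $(\xi+\xi^{-1})(\xi^2+\xi^{-2})=1$ for a
primitive tenth root of unity.

Now apply (\ref{psi}) to $L\cup K$ and restrict only to the divisors of $K$. We
get
$$\chi(G(L;K))=\beta^{|I|}\sum_{J\subset I}\delta^{|J|}\langle L_J\cup K\rangle .$$
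For the unknots of framing $\pm1$, this and Proposition~\ref{kirby}(a) give
$\beta c_+=\xi^{-2}$ and $\beta c_-=\xi^9$. Since $|I|=b_++b_-+b_1(Y)$,
$$\chi(H(Y,K))=\xi^{2b_+-9b_-}\,\chi(G(L;K))=\beta^{\,b_1(Y)}\,\theta(Y,K).$$
This is Theorem~\ref{main}(a), and the proof of the theorem is complete.
$\square$

\section{Problems}

$\quad$

(a) Extend Theorem~\ref{main} to every odd order $p$, using the curve
$x^2=z^{p-2}$. Its genus is $(p-3)/2$, and for $p>5$ a single belt gives a
vector bundle of higher rank in Lemma~\ref{fiber}. We expect that each surgery
component should be replaced by a cable, followed by taking the invariants of
the symmetric group, as in one of the definitions of colored homology proposed
in \cite{Kh2}.

\vspace{0.05in}

(b) Make $H(Y,K)$ natural and extend it to 4-dimensional cobordisms. Decide
whether the resulting invariants distinguish smooth structures.

\vspace{0.05in}

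(c) Prove a K\"unneth formula for connected sums and a duality for the reversal
of orientation.

\vspace{0.05in}

(d) On the lens spaces $L(n,1)$, and in its exact triangle, $H$ behaves like
$\widehat{HF}$. Is there a spectral sequence from $H(Y,\emptyset)$ to
$\widehat{HF}(Y;\C)$, coming from the deformation of the cusp to a node? Does
$H$ detect the 3-sphere?

\end{document}
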